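\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\abs}[1]{\left\vert #1\right\vert}
\newcommand{\E}{{\bf E}}

\title[Monotonicity of the speed for high biases]{A short proof that the speed on a leafless Galton-Watson tree is monotone for high biases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Biased random walk, Galton-Watson tree, speed}
\subjclass[2020]{primary 60K37; secondary 60J80}

\begin{document}

\begin{abstract}
We give a short elementary proof that the speed of the $\beta$-biased random walk on a leafless Galton-Watson tree is strictly increasing on $[2,\infty)$. A further argument extends the range to $(1,\infty)$.
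\end{abstract}

\maketitle

\section{Introduction}

Does a stronger bias make a random walk on a Galton-Watson tree move faster? For trees without leaves, Ben Arous, Fribergh and Sidoravicius~\cite{BFS} showed that it does once the bias is at least $717$ (the threshold is $1160$ in the published version). The purpose of this paper is to give a simpler proof of their theorem.

Here is the model. Let $T$ be a Galton-Watson tree, with law ${\bf P}$ and expectation $\E$, whose offspring variable $Z$ satisfies ${\bf P}[Z=0]=0$. The level $\abs{x}$ of a vertex is its distance to the root. Given a bias $\beta>0$, put
\[
\lambda=1/\beta.
\]
The $\beta$-biased walk $(X_t)_{t\geq0}$ starts at the root, which it always leaves towards a uniformly chosen child. From any other vertex with $k$ children, it moves
\begin{enumerate}
\item to the parent with probability $\lambda/(\lambda+k)$,
\item to each child with probability $1/(\lambda+k)$.
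\end{enumerate}
Lyons, Pemantle and Peres~\cite{LPP} proved that there is a deterministic number $v=v(\beta)$, the speed, such that for almost every tree
\begin{equation}\label{lln}
\abs{X_t}/t\longrightarrow v \qquad\text{almost surely.}
\end{equation}
This fact, which defines $v$, is the only result that we take from the literature. We prove the following theorem, which contains that of~\cite{BFS}.

\begin{theorem}\label{main}
If ${\bf P}[Z=0]=0$, then $v$ is strictly increasing on $[2,\infty)$.
\end{theorem}

Monotonicity on the whole transient range $\beta>1/\E[Z]$ was conjectured in~\cite{LPP}, see also~\cite{LPP2}. Two approaches to high biases are known. The one in~\cite{BFS} couples three walks and estimates the ways in which they can separate before a common regeneration time. The other is due to A\"{\i}d\'ekon, who reached $\beta\geq2$ in an unpublished note~\cite{Anote}; we rely on the account given by Song, Wang and Xiang~\cite{SWX}, who extended it. It starts from the formula of~\cite{A} for $v$ in terms of escape probabilities, shows that these are differentiable in the bias, and bounds the derivative of the formula. Most of the work then lies in the formula itself, which is obtained in~\cite{A}, in greater generality, by identifying the limiting law of the tree seen from the walker.

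Our main observation is that, for $\beta>1$ and without leaves, the formula has a very short proof. The mean time spent at level $n+1$ is obtained from the mean time spent at level $n$ by applying a linear operator, and two exchanges of independent trees show that this operator preserves an explicit measure. Under that measure all levels take the same mean time, so the speed can be read off at level $0$. The outcome is a ratio of two expectations, and for $\beta\geq2$ the two integrands move in opposite directions on each fixed tree. Thus we need no regeneration times, no process seen from the walker, and no derivatives.

\begin{remark}
Several ingredients have earlier sources. Proposition~\ref{formula} is A\"{\i}d\'ekon's formula, and only its derivation is ours. The measure $\mu$ of Section~\ref{sec_measure}, weighted by the escape probability and normalized, is the stationary measure of the harmonic flow found by Lin~\cite{Lin} and Rousselin~\cite{R}, and Lemma~\ref{invariance} is a form of their result, resting on the same symmetry. A related symmetry appears in~\cite{S}. Lemma~\ref{escape} and Section~\ref{sec_compare} are derivative-free versions of the estimates in~\cite{Anote,SWX}. Two biases are also compared directly through the ratio $(1+v)/(1-v)$ in~\cite{MK}, with computer assistance and for one offspring law.
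\end{remark}

The proof of Theorem~\ref{main} occupies Sections~\ref{sec_killed} to~\ref{sec_compare}. The last section is not needed for it, and contains two complements. The first lowers the threshold to $1$, which to our knowledge is new when ${\bf P}[Z=1]>0$.

\begin{theorem}\label{one}
If ${\bf P}[Z=0]=0$, then $v$ is strictly increasing on $(1,\infty)$.
\end{theorem}

The second recovers the refinement of~\cite{BFS} in terms of the minimal degree.

\begin{theorem}\label{degree}
If $Z\geq d$ almost surely for an integer $d\geq2$, then $v$ is strictly increasing on $[2/d,\infty)$.
\end{theorem}

More is known for such trees: the range $\beta\geq(1+\sqrt{1-1/d})/d$ is covered in~\cite{SWX}, and a recent preprint of Schwarzfischer~\cite{S} treats the whole transient range when $Z\geq4$ and $\E[Z]<\infty$. Both take the formula for the speed as an input. For general offspring laws, we leave the range $1/\E[Z]<\beta<1$ open.

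Until Section~\ref{sec_degree} we assume that $0<\lambda<1$. All trees are rooted, locally finite and without leaves.

\section{A killed random walk}\label{sec_killed}

Fix a tree $T$. Let $Z$ be the number of children of its root and $T_1,\ldots,T_Z$ the subtrees rooted at these children. The \emph{killed walk} is obtained by killing $X$ with probability $\lambda/(\lambda+Z)$ each time it is about to leave the root. One may think of killing as a step to an extra parent of the root. In particular, from the moment a walk enters $T_i$ until it leaves $T_i$, it behaves as the killed walk on $T_i$.

Let $e(T)$ be the probability of never being killed, and set
\[
S=\sum_{i=1}^Z e(T_i).
\]

\begin{lemma}\label{escape}
On every tree, $e=S/(\lambda+S)$ and $e\geq1-\lambda$. As functions of $\lambda$, $e$ is nonincreasing and $e/(1-\lambda)$ is nondecreasing.
\end{lemma}

\begin{proof}
Let $e_n(T)$ be the probability that the killed walk reaches level $n$. Then $e_0=1$, and $e_n\downarrow e$ because the walk cannot survive forever in a finite set. Conditioning on the first step gives
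\[
(\lambda+Z)e_{n+1}(T)=\sum_{i=1}^Z\bigl[e_n(T_i)+(1-e_n(T_i))e_{n+1}(T)\bigr].
\]
With $y_n=e_n/(1-\lambda)$, this can be written in the two forms
\begin{equation}\label{rec}
\begin{aligned}
\frac1{e_{n+1}(T)}&=1+\frac{\lambda}{\sum_i e_n(T_i)},\\
\frac1{y_{n+1}(T)}&=1-\lambda\Bigl(1-\frac1{\sum_i y_n(T_i)}\Bigr).
\end{aligned}
\end{equation}
By induction, the first shows that $e_n$ is nonincreasing in $\lambda$, and the second that $y_n$ is at least $1$ and nondecreasing in $\lambda$. Now let $n\to\infty$.
\end{proof}

Let $N_n$ be the number of visits of the killed walk to level $n$, and let $g_n(T)$ be its mean on the tree $T$. For a function $f$ of a tree, define
\[
Lf(T)=\frac1{\lambda+S}\sum_{i=1}^Z f(T_i).
\]

\begin{lemma}\label{times}
The functions $g_n$ are bounded uniformly in $n$ and $T$, and
\[
g_0=\frac{\lambda+Z}{\lambda+S},\qquad g_{n+1}=Lg_n.
\]
Moreover $v>0$, and $(g_0+\cdots+g_{n-1})/n\to e/v$ for ${\bf P}$-almost every tree.
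\end{lemma}

\begin{proof}
From any vertex, the walk steps to a child and never comes back with probability at least $(1-\lambda)/2$, by Lemma~\ref{escape}. Hence $N_n$ is stochastically dominated by a geometric variable whose parameter depends only on $\lambda$. Its first two moments are therefore bounded uniformly in $n$ and $T$.

Each visit to the root is the last one with probability $(\lambda+S)/(\lambda+Z)$, which gives $g_0$. Conditioning on the first step gives
\[
(\lambda+Z)g_{n+1}(T)=\sum_{i=1}^Z\bigl[g_n(T_i)+(1-e(T_i))g_{n+1}(T)\bigr],
\]
that is, $g_{n+1}=Lg_n$.

Finally, fix a tree on which \eqref{lln} holds and consider $(N_0+\cdots+N_{n-1})/n$. If the walk is killed, this average tends to $0$. Otherwise, which has probability $e(T)>0$, it equals $\#\{t:\abs{X_t}<n\}/n$ and tends to $1/v$. The averages are bounded in $L^2$, so their limit is finite and their means converge to $e(T)/v$.
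\end{proof}

\section{Reading the speed at the root}\label{sec_measure}

From now on $T$ is a Galton-Watson tree and $T_0$ is an independent copy of it. Given $Z$, the trees $T_0,T_1,\ldots,T_Z$ are then i.i.d. Put
\[
W=\sum_{i=0}^Z e(T_i),\qquad D=W-(1-\lambda),\qquad \Phi=\frac WD.
\]
Lemma~\ref{escape} gives $D\geq S$ and $W\geq(Z+1)(1-\lambda)$, so that
\begin{equation}\label{phi}
1\leq\Phi\leq\frac{Z+1}Z.
\end{equation}
We define a measure $\mu$ on trees by
\[
\mu(f)=\E\Bigl[\frac{\lambda+S}{D}\,f(T)\,e(T_0)\Bigr].
\]
It is finite, since $(\lambda+S)/D\leq1/e(T)\leq1/(1-\lambda)$.

\begin{lemma}\label{invariance}
For every measurable $f\geq0$, we have $\mu(Lf)=\mu(f)$.
\end{lemma}

\begin{proof}
Since $1-e(T)=\lambda/(\lambda+S)$, the quantity
\[
\frac{D}{\lambda+S}=1-\frac{1-e(T_0)}{\lambda+S}=1-\frac{(1-e(T))(1-e(T_0))}{\lambda}
\]
is symmetric in $T$ and $T_0$. Exchanging these two trees, we get
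\[
\mu(f)=\E\Bigl[\frac{\lambda+S}D\,e(T)f(T_0)\Bigr]=\E\Bigl[\sum_{i=1}^Z\frac{e(T_i)f(T_0)}D\Bigr].
\]
Now condition on $Z$ and exchange $T_i$ and $T_0$ in the $i$-th term. This does not change $D$, so
\[
\mu(f)=\E\Bigl[\sum_{i=1}^Z\frac{f(T_i)e(T_0)}D\Bigr]=\mu(Lf).\qedhere
\]
\end{proof}

\begin{proposition}\label{formula}
We have
\[
\frac{1+v}{1-v}=\frac{B}{\lambda A},\qquad\text{where}\quad A=\E\Bigl[\frac{\Phi}{Z+1}\Bigr],\quad B=\E\Bigl[\frac{Z\Phi}{Z+1}\Bigr].
\]
\end{proposition}

\begin{proof}
By Lemmas~\ref{times} and~\ref{invariance}, $\mu(g_n)=\mu(g_0)$ for all $n$. Averaging over $n$ and using bounded convergence, we find $\mu(g_0)=\mu(e)/v$.

By exchangeability, $A=\E[e(T_0)/D]$ and $B=\E[Ze(T_0)/D]$. The functions $g_0$, $L1$ and $1-e$, once multiplied by $\lambda+S$, equal $\lambda+Z$, $Z$ and $\lambda$. Since $\mu(1)=\mu(L1)$, it follows that
\[
\mu(g_0)=B+\lambda A,\qquad \mu(e)=\mu(L1)-\mu(1-e)=B-\lambda A.
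\]
Hence $v=(B-\lambda A)/(B+\lambda A)$, as claimed.
\end{proof}

\section{Varying the bias on a fixed tree}\label{sec_compare}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $T$ and $T_0$, and write
\begin{equation}\label{two}
\frac1\Phi=1-\frac{1-\lambda}W,\qquad
\frac1{\lambda\Phi}=1+\Bigl(\frac1\lambda-1\Bigr)\Bigl(1-\frac1W\Bigr).
\end{equation}
By Lemma~\ref{escape}, $W/(1-\lambda)$ is nondecreasing in $\lambda$, so the first identity shows that $\Phi$ is nonincreasing on $(0,1)$. By the same lemma, $W$ is nonincreasing, and $W\geq2(1-\lambda)>1$ for $\lambda<1/2$. So the second identity shows that $\lambda\Phi$ is strictly increasing on $(0,1/2]$.

Taking expectations, $B$ is nonincreasing and $\lambda A$ is strictly increasing in $\lambda\in(0,1/2]$. By Proposition~\ref{formula}, $v$ is strictly increasing in $\beta=1/\lambda\in[2,\infty)$.
\end{proof}

\section{Two extensions}

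\subsection{All biases larger than one}

For $\lambda>1/2$ we replace the pointwise monotonicity of $\lambda\Phi$ by an estimate on average. Let
\[
a=\E\Bigl[\frac1Z\Bigr],\qquad \alpha=\E\Bigl[\frac1{Z+1}\Bigr],\qquad H(\lambda)=\E\Bigl[\frac{\sqrt\lambda}{(Z+1)D}\Bigr].
\]

\begin{lemma}\label{H}
The function $H$ is nondecreasing on $(0,1)$, and
\[
H(\lambda)\leq\frac{\alpha\sqrt\lambda}{1+\lambda-2\lambda a}.
\]
\end{lemma}

\begin{proof}
Consider a path of the killed walk which steps to the extra parent at time $n$. Exactly $(n+1)/2$ of its steps go towards a parent. If its position at time $t$ has $k_t$ children, its probability is thus
\[
\sqrt\lambda\,\prod_{t=0}^{n-1}\frac{\sqrt\lambda}{\lambda+k_t}.
\]
For $k\geq1$, the function $\sqrt\lambda/(\lambda+k)$ increases on $(0,1)$. Summing over paths shows that $(1-e)/\sqrt\lambda$ is nondecreasing. Therefore
\[
\frac D{\sqrt\lambda}=\frac{\lambda+Z}{\sqrt\lambda}-\sum_{i=0}^Z\frac{1-e(T_i)}{\sqrt\lambda}
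\]
is nonincreasing, which proves the first claim.

Next, $1/e(T)=1+\lambda/S\leq1+\lambda Z^{-2}\sum_{i=1}^Z1/e(T_i)$ by the Cauchy-Schwarz inequality. As $1/e$ is bounded, taking expectations yields $\E[1/e]\leq1/(1-\lambda a)$. For $c\geq0$ the map $x\mapsto x/(1+cx)$ is increasing and concave on $(0,\infty)$, so Jensen's inequality applied to $1/e$ gives
\[
\E\Bigl[\frac1{e+c}\Bigr]\leq\frac1{1-\lambda a+c}.
\]
We use this for $T_0$ with $c=e(T_1)-1+\lambda$, and then for $T_1$ with $c=\lambda(1-a)$, to obtain
\[
\E\Bigl[\frac1{e(T_0)+e(T_1)-1+\lambda}\Bigr]\leq\frac1{1+\lambda-2\lambda a}.
\]
The denominator on the left is at most $D$ and is independent of $Z$. The second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{one}]
We must show that $R(\lambda)=B/(\lambda A)$ is strictly decreasing on $(0,1)$. By Section~\ref{sec_compare}, the function
\[
C(\lambda)=B-A=\E\Bigl[\frac{Z-1}{Z+1}\,\Phi\Bigr]
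\]
is nonincreasing. By \eqref{phi}, we have $0\leq C\leq1-a$, $A\geq\alpha$ and $B\geq1/2$. Also $A=\alpha+(\lambda^{-1/2}-\lambda^{1/2})H$, because $\Phi=1+(1-\lambda)/D$.

Fix $\lambda$, freeze $C$ and $H$ at this value, and set
\[
\psi(s)=\frac1s\Bigl(1+\frac{C(\lambda)}{\alpha+(s^{-1/2}-s^{1/2})H(\lambda)}\Bigr),\qquad 0<s<1.
\]
Then $\psi(\lambda)=R(\lambda)$. The monotonicity of $C$ and $H$ gives $R\geq\psi$ to the left of $\lambda$ and $R\leq\psi$ to the right. Moreover, by Lemma~\ref{H},
\[
\lambda^2A^2\psi'(\lambda)=\frac{1+\lambda}{2\sqrt\lambda}\,CH-AB
\leq\frac\alpha2\Bigl(\frac{(1+\lambda)(1-a)}{1+\lambda-2\lambda a}-1\Bigr)<0,
\]
since $(1+\lambda)a>2\lambda a$. Hence $R(s)-R(\lambda)$ has the sign of $\lambda-s$ for all $s$ close enough to $\lambda$.

This holds at every $\lambda\in(0,1)$, which is enough. Indeed, given $x<y$, the set $\{s\in(x,y]:R(s)<R(x)\}$ is nonempty. The local property at its supremum $z$ shows first that $R(z)<R(x)$, and then that $z=y$.
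\end{proof}

\subsection{Trees with at least $d$ children per vertex}\label{sec_degree}

\begin{proof}[Proof of Theorem~\ref{degree}]
Let $0<\lambda\leq d/2$. If we now put $y_n=e_n/(1-\lambda/d)$, the second line of \eqref{rec} becomes
\[
\frac1{y_{n+1}(T)}=1-\lambda\Bigl(\frac1d-\frac1{\sum_iy_n(T_i)}\Bigr).
\]
The induction of Lemma~\ref{escape} shows that $e$ is nonincreasing, that $e/(d-\lambda)$ is nondecreasing, and that $e\geq1-\lambda/d\geq1/2$. So the walk steps to a child and never comes back with probability at least $1/3$, and $D\geq(\lambda+S)/2$. These bounds give the geometric domination in Lemma~\ref{times} and the finiteness of $\mu$, and Proposition~\ref{formula} follows as before.

It remains to check that $\Phi$ is nonincreasing and $\lambda\Phi$ strictly increasing. On $(0,1]$ this follows from \eqref{two} as in Section~\ref{sec_compare}, because $W\geq3/2$, and $\Phi=1$ at $\lambda=1$. On $[1,d/2]$, the function $1/\Phi=1+(\lambda-1)/W$ is nondecreasing, and
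\[
\frac1{\lambda\Phi}=\frac1\lambda+\frac{\lambda-1}{\lambda(d-\lambda)}\,w,\qquad\text{where}\quad w=\frac{d-\lambda}W\leq\frac d{d+1}.
\]
Since $w$ is nonincreasing and its coefficient is nonnegative, it suffices that the right-hand side be strictly decreasing in $\lambda$ for fixed $w\in(0,1)$. Its derivative is
\[
\frac1{\lambda^2}\Bigl(w-1-w\,\frac{(d-1)(d-2\lambda)}{(d-\lambda)^2}\Bigr)<0.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} E.~A\"{\i}d\'ekon, Speed of the biased random walk on a Galton-Watson tree, \emph{Probab. Theory Related Fields} {\bf 159} (2014), 597--617.

\bibitem{Anote} E.~A\"{\i}d\'ekon, unpublished note on the monotonicity of the speed of the biased random walk on a Galton-Watson tree (2013), as described in~\cite{SWX}.

\bibitem{BFS} G.~Ben Arous, A.~Fribergh and V.~Sidoravicius, A proof of the Lyons-Pemantle-Peres monotonicity conjecture for high biases, arXiv:1111.5865 (2011). Published version: \emph{Comm. Pure Appl. Math.} {\bf 67} (2014), 519--530.

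\bibitem{Lin} S.~Lin, Harmonic measure for biased random walk in a supercritical Galton-Watson tree, arXiv:1707.01811 (2017).

\bibitem{LPP} R.~Lyons, R.~Pemantle and Y.~Peres, Biased random walks on Galton-Watson trees, \emph{Probab. Theory Related Fields} {\bf 106} (1996), 249--264.

\bibitem{LPP2} R.~Lyons, R.~Pemantle and Y.~Peres, Unsolved problems concerning random walks on trees, in \emph{Classical and Modern Branching Processes}, Springer, New York, 1997, 223--237.

\bibitem{MK} M.~Mandarapu and S.~Kunkunuru, A computer-assisted proof of speed monotonicity for the biased random walk on a Galton-Watson tree beyond the known range, arXiv:2609.29894 (2026).

\bibitem{R} P.~Rousselin, Invariant measures, Hausdorff dimension and dimension drop of some harmonic measures on Galton-Watson trees, arXiv:1708.06965 (2017).

\bibitem{S} F.~Schwarzfischer, A proof of the Lyons-Pemantle-Peres monotonicity conjecture for high offspring laws, arXiv:2611.25882 (2026).

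\bibitem{SWX} H.~Song, L.~Wang and K.~Xiang, The speed of a biased walk on a Galton-Watson tree without leaves is monotonic for low values of bias, \emph{J. Appl. Probab.} (2025). Earlier version: arXiv:1610.08151.

\end{thebibliography}

\end{document}
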